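\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathrm{N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Exp}{\mathbf{E}}

\title{A Short Proof of the Approximate\\ Loebl--Koml\'os--S\'os Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of a theorem of Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi: if $\alpha>0$ is fixed and $k$ is large, then a graph in which a $(\frac12+\alpha)$-fraction of the vertices have degree at least $(1+\alpha)k$ contains all $k$-vertex trees.

The proof uses neither the Regularity Lemma nor the sparse decomposition. We cut the tree into pieces of constant size and take an extremal fractional matching in the host graph itself. A random splitting and Hall's theorem turn this matching into a stock of disjoint copies of the pieces, from which the tree is assembled greedily.
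\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Statement of the problem}

A graph of minimum degree $k-1$ contains all trees on $k$ vertices, since they can be built one leaf at a time. Loebl, Koml\'os and S\'os proposed that it is enough to ask this of half of the vertices.

\begin{conjecture}[\cite{EFLS}]\label{conj:LKS}
If at least half of the vertices of a graph have degree at least $k-1$, then the graph contains all trees on $k$ vertices.
\end{conjecture}

Our subject is the approximate form of this conjecture, established by Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi.

\begin{theorem}[\cite{HKPSSS}]\label{thm:main}
Given $\alpha>0$, there is $k_0$ with the following property. If $k>k_0$, and at least $(\frac12+\alpha)n$ of the $n$ vertices of a graph $G$ have degree at least $(1+\alpha)k$, then every tree on $k$ vertices is a subgraph of $G$.
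\end{theorem}

The published proof~\cite{series} takes four papers and about two hundred pages, and we know of no other. Here we prove Theorem~\ref{thm:main} in full. The only results we quote are Hall's theorem, Hoeffding's inequality and the Lov\'asz Local Lemma.

\subsection{Regularity and earlier work}

For $k$ linear in $n$ the problem has been treated by the regularity method. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} settled the case $k=n/2$ approximately, and Zhao~\cite{Zhao} did so exactly for large $n$. Piguet and Stein~\cite{PS} obtained the approximate result for all linear $k$. The exact result for large graphs in this range is due to Cooley~\cite{Cooley} and to Hladk\'y and Piguet~\cite{HP}.

When $k=o(n)$, a regular partition may miss all the edges of $G$. In~\cite{HKPSSS} it is replaced by the sparse decomposition, which originates in work of Ajtai, Koml\'os, Simonovits and Szemer\'edi. This decomposition has four parts, and their interaction leads to ten configurations in which the tree has to be embedded. The survey~\cite{survey} asks for an approach to Conjecture~\ref{conj:LKS} that does without the sparse decomposition, or even without regular pairs. We give one for the approximate version.

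\subsection{Related tree containment problems}

Pokrovskiy's hyperstability theorem~\cite{Pok} offers another way to pass from dense to sparse host graphs, but only for trees of bounded degree; see~\cite{DPRS} for an application. The Erd\H os--S\'os Conjecture, in which the average degree replaces the median degree, was recently proved by GPT-6 Astra by counting vertex orderings; see Riordan and Scott~\cite{RS}. The hypothesis of Theorem~\ref{thm:main} only forces an average degree of about $k/2$, and we use neither that result nor its method.

\subsection{Overview of the proof of Theorem~\ref{thm:main}}

We remove a small fraction of the vertices of the tree, the \emph{cut vertices}, so that the remaining components, the \emph{shrubs}, have order bounded by a constant. (In~\cite{HKPSSS} their order may be linear in $k$.) There are then only boundedly many kinds of shrubs. Before embedding anything, we lay out in $G$ disjoint copies of each kind, which we call \emph{tiles}. Suppose that every possible image of a cut vertex is adjacent to the roots of as many tiles of each kind as the whole tree requires. Then the embedding never runs out of tiles, because a shrub uses up one tile and does not touch any other. It plays no role whether $G$ is locally dense or expanding.

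The tiles come from a fractional matching whose edge weights are $O(1/k)$. Each vertex of $G$ chooses at random which vertex of which kind of shrub it will represent. Since the weights are small, Hall's condition holds between the resulting classes.

An extremal fractional matching leads to one of two configurations. In the first there are tiles for all shrubs. In the second there are fewer tiles, but the shrubs left over can be added greedily at the end. Section~\ref{sec:cut} cuts the tree, Sections~\ref{sec:match} and~\ref{sec:rough} find a configuration, Section~\ref{sec:clean} cleans it, and Section~\ref{sec:embed} embeds the tree.

Several ingredients are adapted from earlier work, although we prove all that we need. Lemma~\ref{lem:cut} is a reduced form of the fine partitions of~\cite[Section~3]{HKPSSS}, which go back to~\cite{AKS,PS}. The two configurations, and the Gallai--Edmonds argument and double counting that produce them, are modelled on~\cite{PS} and~\cite[Section~6]{HKPSSS}. The edge-minimal host graph, the gap in the degree sequence, the random splitting in proportion to the parts of the tree, and the amortized cleaning also come from~\cite{HKPSSS}. Oriented fractional matchings are used for tree embedding in~\cite{DPRS}, there in a cluster graph. Building small trees from matchings between random vertex sets is a known device in dense graphs; see for instance~\cite{KM}. What we add is that a fractional matching with small weights, through its tiles, can replace the whole sparse decomposition.

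\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $G$ is a graph with vertex set $V$ and $n=|V|\ge1$. We write $\N(v)$ for the neighbourhood of $v$, and put $\deg(v,X):=|\N(v)\cap X|$ and $\vol(X):=\sum_{v\in X}\deg(v)$. An \emph{arc} is an ordered pair of adjacent vertices, and $e(X,Y)$ is the number of arcs in $X\times Y$; the sets $X$ and $Y$ may overlap. For a function $z$ on $V$ we put $z(X):=\sum_{v\in X}z(v)$. The order of a tree $F$ is $v(F)$.

Hoeffding's inequality~\cite{Hoe} says that a sum of $q$ independent random variables with values in $[0,M]$ deviates from its mean by more than $x$ with probability at most $2\exp(-2x^2/(qM^2))$. The Local Lemma~\cite[Chapter~5]{AS} concerns finitely many events, each of probability at most $p$ and each mutually independent of all but at most $\Delta$ of the others. It says that if $\mathrm{e}p(\Delta+1)\le1$, then with positive probability none of them occurs. We use both only through the next lemma.

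\begin{lemma}[Random splitting]\label{lem:split}
Let $k$ be large in terms of $M\ge1$. Split $V$ at random into at most $M$ classes $V_i$, where the vertices choose their classes independently, and vertices of degree more than $Mk$ choose deterministically. For each vertex $u$ let at most $M$ \emph{tests at $u$} be given, each of which is a function $z:V\to[0,M]$ supported on at most $Mk$ neighbours of $u$. Then with positive probability
\[
|z(V_i)-\Exp z(V_i)|\le k^{2/3}\qquad\text{for every test $z$ and every class $V_i$.}
\]
\end{lemma}

\begin{proof}
Each inequality fails with probability at most $2\exp(-2k^{1/3}/M^3)$. It is determined by at most $Mk$ non-deterministic choices. Each such choice is made by a vertex with at most $Mk$ neighbours, and so affects at most $M^3k$ inequalities. The Local Lemma applies with $\Delta=M^4k^2$.
\end{proof}

\section{Cutting trees}\label{sec:cut}

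Let $W$ be a non-empty set of vertices of a tree $T$. The components of $T-W$ are called \emph{shrubs}. A shrub is an \emph{end shrub} if exactly one edge joins it to $W$, and \emph{internal} otherwise.

\begin{lemma}\label{lem:cut}
Let $T$ be a tree of order $k$, and let $1\le r<k$ be an integer. There are a non-empty set $W\subseteq V(T)$ and a labelling $T_A,T_B$ of the colour classes of $T$ such that
\begin{enumerate}[(a)]
\item $|W|\le 3k/r$, and each shrub has order at most $r$;
\item each shrub is either an \emph{$A$-shrub}, meaning that all its neighbours in $W$ lie in $T_A$, or a \emph{$B$-shrub}, meaning that it is an end shrub whose neighbour in $W$ lies in $T_B$;
\item the total order of the $B$-shrubs is at most that of the end $A$-shrubs.
\end{enumerate}
\end{lemma}

\begin{proof}
Root $T$. While more than $r$ vertices remain, take a vertex farthest from the root whose remaining subtree has more than $r$ vertices, put it in $W_0$, and delete that subtree. Then $1\le|W_0|\le k/r$, and the shrubs of $W_0$ have order at most $r$. Label the colour classes so that the end shrubs attached to $T_A$ have total order at least that of the end shrubs attached to $T_B$.

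Obtain $W$ from $W_0$ by adding each vertex of an internal shrub that has a neighbour in $W_0\cap T_B$. The added vertices lie in $T_A$, so the internal shrubs break up into $A$-shrubs. The end shrubs are unchanged. This gives (b) and (c).

Suppose that $W_0$ has $p$ internal shrubs, joined to it by $q\ge2p$ edges. Contracting these shrubs leaves a tree, so $q\le p+|W_0|$. Hence $q\le2|W_0|$ and $|W|\le 3|W_0|$.
\end{proof}

\section{Augmenting a fractional matching}\label{sec:match}

A \emph{fractional matching} in a graph $H$ is a function $w:E(H)\to[0,1]$ such that $w(v):=\sum_{e\ni v}w(e)$ is at most $1$ for each vertex $v$. An edge $e$ is \emph{positive} if $w(e)>0$. We need a decomposition of Gallai--Edmonds type for fractional matchings with small weights.

\begin{lemma}\label{lem:match}
Let $H$ be a graph, $S\subseteq V(H)$ and $\ell>0$. There are a fractional matching $w$ with all edge weights at most $1/\ell$, and a partition $V(H)=I\cup J\cup R$, such that the following hold for $s(v):=1-w(v)$.
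\begin{enumerate}[(M1)]
\item $s$ vanishes on $J\cup R$.
\item A positive edge with one end in $J$ has its other end in $I$.
\item $\deg_H(v,I\cup R)\le\ell$ for $v\in I$, and $\deg_H(v,I)\le\ell$ for $v\in R$.
\item If $uv$ is positive and $u\notin S$, then $s(\N_H(v)\cap S)\le\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the fractional matchings with edge weights at most $1/\ell$, let $w$ maximize $w(V(H))+w(S)$. Call an edge \emph{full} if its weight is $1/\ell$. Each vertex lies on at most $\ell$ full edges.

A walk $v_0v_1\dots v_q$, with $q\ge0$, is \emph{alternating} if $s(v_0)>0$, the edges $v_0v_1,v_2v_3,\dots$ are not full, and the edges $v_1v_2,v_3v_4,\dots$ are positive. If $q$ is odd, then $s(v_q)=0$. Otherwise we could alternately add and subtract a small amount along the walk, counting repeated edges with multiplicity. This would increase $w(v_0)$ and $w(v_q)$ and change no other vertex weight.

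Let $I$ and $J$ be the sets of last vertices of alternating walks of even and of odd length, respectively. They are disjoint, since an even walk to $v$ followed by the reverse of an odd walk to $v$ is a walk of the sort just excluded. Let $R$ consist of the remaining vertices.

Walks of length zero give (M1), and extending an odd walk by a positive edge gives (M2). Extending an even walk shows that every edge from $I$ to $I\cup R$ is full, which gives (M3). For (M4), let $x\in\N_H(v)\cap S$ have $s(x)>0$. Then $vx$ is full, as otherwise moving a little weight from $uv$ to $vx$ would increase $w(S)$ and preserve $w(V(H))$.
\end{proof}

\section{Rough structure of the host graph}\label{sec:rough}

\subsection{Configurations}

Let $\eps\in(0,\frac1{20}]$, $\Omega\ge1$ and $k\in\mathbb N$. From now on we write
\[
K:=(1+\eps)k.
\]
For a non-negative function $f$ on the arcs of $G$, put $f^+(x):=\sum_y f(x,y)$ and $f^-(y):=\sum_x f(x,y)$. We call $f$ \emph{$\Omega$-spread} if $f^+\le1$, $f^-\le1$, $f\le\Omega/k$, and $f$ vanishes on all arcs with an end of degree more than $\Omega k$.

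In the next definition, $A$ and $B$ will host the cut vertices from $T_A$ and $T_B$, while $f$ and $g$ will supply the tiles for the $A$-shrubs and the $B$-shrubs.

\begin{definition}[Configuration]\label{def:conf}
Let $A,B\subseteq V$, not necessarily disjoint, let $f$ and $g$ be $\Omega$-spread, and let $t\in\{1,2\}$. Put $s:=1-\max\{g^+,g^-\}$. The \emph{surpluses} of $a\in A$ and $b\in B$ are
\[
\sigma_A(a):=f^+(\N(a))-K,\qquad
\sigma_B(b):=\begin{cases}
g^+(\N(b))-K&\text{if }t=1,\\
g^+(\N(b))+s(\N(b)\cap A)-K/2&\text{if }t=2.
\end{cases}
\]
We call $(A,B,f,g)$ an \emph{$(\eps,\Omega)$-configuration of type $t$} if all surpluses are non-negative and, when $t=2$, also $f^++f^-\le1$. It is \emph{$\beta$-rough} if $e(A,B)\ge\beta kn$, and $\sigma_A(a)\ge\beta\deg(a)$ and $\sigma_B(b)\ge\beta\deg(b)$ for all $a\in A$ and $b\in B$.
\end{definition}

\subsection{Finding a configuration}

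\begin{lemma}\label{lem:rough}
Let $\alpha\in(0,\frac12]$ and $\eps:=\alpha/10$. There are $\Omega\ge1$ and $\beta\in(0,1)$ such that the following holds for all $k$. If at least $(\frac12+\alpha)n$ vertices of $G$ have degree at least $(1+\alpha)k$, then some subgraph of $G$ either has minimum degree at least $k$ or has a $\beta$-rough $(\eps,\Omega)$-configuration.
\end{lemma}

\begin{proof}
Let $\eta\le\eps$ be the reciprocal of an integer, and sufficiently small in terms of $\eps$. The constants implicit in $O(\cdot)$ below depend on $\eps$ only. Put
\[
Q:=16/\eps^2,\qquad \Omega:=Q^{1/\eta}/\eta,\qquad \beta:=\eps^2/(8\Omega)\le\eta.
\]
Let $d:=\lceil(1+\alpha)k\rceil\le2k$, let $L$ be the set of vertices of degree at least $d$, and let $S:=V\setminus L$. Then $|L|-|S|\ge2\alpha n$. Delete edges for as long as all degrees in $L$ can be kept at least $d$. Afterwards every edge has an end of degree exactly $d$, so $\vol(V)\le4kn$. We may assume that no subgraph has minimum degree at least $k$. Hence any $q$ vertices span at most $kq$ edges.

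\medskip\noindent\textbf{Step 1: Vertices of huge degree.}
By averaging over the values $D=Q^j/\eta$ with $0\le j<1/\eta$, we find $D\in[1/\eta,\Omega]$ such that the vertices with degree in $(Dk,QDk]$ have volume at most $4\eta kn$. Let
\[
\Psi:=\{v:\deg(v)>Dk\},\qquad Y:=\{v:\deg(v,\Psi)\ge K\}.
\]
Then $|\Psi|\le4\eta n$. All neighbours of vertices of $\Psi$ have degree exactly $d$, so $Y\cap\Psi=\emptyset$. From $K|Y|\le e(Y,\Psi)\le k(|Y|+|\Psi|)$ we get $|Y|\le|\Psi|/\eps$, and so $\vol(Y)=O(\eta kn)$.

Let $\Psi_1$ be the set of vertices that have degree more than $QDk$ and have at least half of their neighbours outside $Y$. The set $\Psi_0:=\Psi\setminus\Psi_1$ satisfies
\begin{equation}\label{eq:psi}
\vol(\Psi_0)\le4\eta kn+2\vol(Y)=O(\eta kn).
\end{equation}

\medskip\noindent\textbf{Step 2: Two candidates.}
Apply Lemma~\ref{lem:match} to $G-\Psi$, $S$ and $\ell:=\eps k$, to obtain $w,s,I,J,R$. Give weight $0$ to the edges at $\Psi$, so that $s=1$ on $\Psi$. On the arcs of $G-\Psi$ define
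\[
g(x,y):=w(xy),\qquad f(x,y):=(1-\eps)\,w(xy)\,\mathbf 1_{x\in J}+\frac{\eps}{2Dk},
\]
and let $f$ and $g$ vanish on all other arcs. Then $g^+=g^-=1-s$, in agreement with Definition~\ref{def:conf}. By (M2), no positive edge has both ends in $J$, so $f^+(v)+f^-(v)\le(1-\eps)w(v)+\eps\le1$ for all $v$. Both $f$ and $g$ are at most $1/(\eps k)$, so they are $\Omega$-spread. Put
\begin{align*}
Z&:=\{v\in I\cup R:\deg(v,\Psi)>\eps k\},& A_0&:=(L\cap I)\setminus Z,& A&:=A_0\cup\Psi_1,\\
B&:=\{v\in L\setminus\Psi: s(\N(v)\setminus A)\le\tfrac12\deg(v)\},& C&:=(L\cap R)\setminus Z.
\end{align*}
Our candidates are $(C,C,g,g)$, of type~1, and $(A,B,f,g)$, of type~2. We check that each vertex $v$ of these sets has surplus at least $\beta\deg(v)$. For $v\notin\Psi$ a surplus of $\eps k$ is enough.
\begin{itemize}
\item If $v\in C$, then $g^+(\N(v))\ge\deg(v,J\cup R)\ge d-2\eps k\ge K+\eps k$, by (M1) and (M3).
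\item If $v\in B$, then $g^+(\N(v))+s(\N(v)\cap A)=\deg(v)-s(\N(v)\setminus A)\ge d/2\ge K/2+\eps k$.
\item If $v\in A_0$, then (M3) gives
\begin{equation}\label{eq:AJ}
\deg(v,J)\ge d-2\eps k.
\end{equation}
As $f^+\ge1-\eps$ on $J$, we have $f^+(\N(v))\ge(1-\eps)(1+8\eps)k\ge K+\eps k$.
\item Let $v\in\Psi_1$. Each $x\in\N(v)\setminus Y$ has at least $d-K\ge\eps k$ neighbours outside $\Psi$, so $f^+(x)\ge\eps^2/(2D)$. Since $\deg(v)>QDk$, it follows that
\[
f^+(\N(v))\ge\frac{\eps^2}{4D}\deg(v)\ge2k+\beta\deg(v).
\]
\end{itemize}
So one of the candidates is a $\beta$-rough configuration unless
\begin{equation}\label{eq:few}
e(C,C)<\eta kn\qquad\text{and}\qquad e(A,B)<\eta kn.
\end{equation}
We assume~\eqref{eq:few} and derive a contradiction.

\medskip\noindent\textbf{Step 3: The matching has little weight inside $L$.}
Let $v\in Z$ have at most $\eps k/2$ neighbours in $\Psi_0$. Then $\deg(v,A)\ge\eps k/2$. Also $v\in B$, because $\deg(v)=d$, and by (M1) and (M3) we have $s(\N(v)\setminus A)\le\deg(v,I)+\deg(v,\Psi_0)\le2\eps k$. Therefore $|Z|\cdot\eps k/2\le\vol(\Psi_0)+e(A,B)$, and $|Z|=O(\eta n)$ by~\eqref{eq:psi} and~\eqref{eq:few}. For $X:=\Psi_0\cup Z$ we conclude that
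\begin{equation}\label{eq:X}
\vol(X)=O(\eta kn),\qquad\text{and $s$ vanishes outside $A\cup S\cup X$.}
\end{equation}

Let $X':=\{v:\deg(v,X)>\frac14\deg(v)\}$, so that $\vol(X')\le4\vol(X)$. Consider a positive edge $uv$ with $u,v\in L\setminus(X\cup X')$. By~\eqref{eq:X} and (M4),
\[
s(\N(v)\setminus A)\le s(\N(v)\cap S)+\deg(v,X)\le\eps k+\tfrac14\deg(v)\le\tfrac12\deg(v).
\]
Thus $v\in B$, and likewise $u\in B$. By (M2), either one of $u,v$ lies in $I$, and hence in $A$, or both lie in $R$, and hence in $C$. So the number of positive edges inside $L$ is at most
\[
\vol(X\cup X')+e(A,B)+e(C,C)=O(\eta kn),
\]
and their total weight is $O(\eta n)$.

\medskip\noindent\textbf{Step 4: Counting $A_0$ in two ways.}
Each vertex of $L\cap(J\cup R)$ has weight $1$, and by (M2) no positive edge joins it to $S\cap J$. By Step~3,
\[
|L\cap(J\cup R)|\le w(S\setminus J)+O(\eta n)=|S|-s(S)-|S\cap J|+O(\eta n).
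\]
The other vertices of $L$ lie in $A_0\cup Z\cup\Psi$. Hence
\begin{equation}\label{eq:lower}
|A_0|\ge|S\cap J|+s(S)+2\alpha n-O(\eta n).
\end{equation}

On the other hand, every $v\in(L\cap J)\setminus B$ satisfies $s(\N(v)\setminus A)>\frac12\deg(v)$, and therefore $\deg(v,A)\le s(\N(v)\setminus A)$. By~\eqref{eq:X}, the number of edges between these vertices and $A$ is at most
\[
\sum_{x\notin A}s(x)\deg(x)\le d\,s(S)+\vol(X).
\]
The other vertices of $J$ lie in $S$ or in $B$. With~\eqref{eq:AJ} we obtain
\[
(d-2\eps k)|A_0|\le e(A_0,J)\le d\,|S\cap J|+e(A,B)+d\,s(S)+\vol(X).
\]
Thus $|A_0|\le|S\cap J|+s(S)+2\eps n+O(\eta n)$. As $\alpha=10\eps$ and $\eta$ is small, this contradicts~\eqref{eq:lower}.
\end{proof}

\section{Cleaning}\label{sec:clean}

We now trade the surpluses for minimum degree conditions. A configuration $(A,B,f,g)$ is \emph{$\gamma$-clean} if $A$ and $B$ are non-empty and
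\begin{enumerate}[(C1)]
\item $\deg(a,B)\ge\gamma k$ for all $a\in A$, and $\deg(b,A)\ge\gamma k$ for all $b\in B$;
\item $\deg(x,A)\ge\gamma k$ whenever $f^+(x)>0$;
\item each value of $f^+,f^-,g^+,g^-$ is either $0$ or at least $\gamma$.
\end{enumerate}

\begin{lemma}\label{lem:clean}
Let $\beta\in(0,1)$ and $\gamma:=\beta^3/(12\Omega)$. A graph with a $\beta$-rough $(\eps,\Omega)$-configuration has a $\gamma$-clean $(\eps,\Omega)$-configuration.
\end{lemma}

\begin{proof}
Keep the graph and the type fixed, and apply the following rules for as long as possible. The surpluses and $s$ always refer to the current $A,B,f,g$.
\begin{enumerate}[(R1)]
\item Remove from $A$, or from $B$, a vertex violating (C1).
\item If $x$ violates (C2), set $f$ to zero on all arcs leaving $x$.
\item If a value violates (C3), set to zero all the terms of which it is the sum.
\item Remove from $A$, or from $B$, a vertex whose surplus there is negative.
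\end{enumerate}
The process stops, and it suffices to show that $e(A,B)>0$ at the end. Let $A^*$ and $B^*$ be the sets removed from $A$ and from $B$ by (R4). Let $\Lambda_A$ be the sum of all decreases of $\sigma_A$ suffered by vertices while they belong to $A$, and define $\Lambda_B$ likewise. By roughness, $\beta\vol(A^*)\le\Lambda_A$ and $\beta\vol(B^*)\le\Lambda_B$.

Only (R2) and (R3) affect $\sigma_A$. Rule (R2) is used at most $n$ times, and each use adds at most $\gamma k$ to $\Lambda_A$. Rule (R3) is used at most $2n$ times for $f$. Each use removes weight less than $\gamma$, and an arc of positive weight counts towards at most $\Omega k$ surpluses. So
\[
\Lambda_A\le\gamma kn+2\gamma\Omega kn\le3\gamma\Omega kn.
\]
The function $s$ never decreases and is at most $1$. Thus $\sigma_B$ decreases only when (R3) is used for $g$, or when a vertex leaves $A$ by (R1) or (R4). In the same way we get
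\[
\Lambda_B\le2\gamma\Omega kn+\gamma kn+\vol(A^*)\le6\gamma\Omega kn/\beta.
\]
Altogether $e(A,B)$ drops by at most $2\gamma kn+\vol(A^*)+\vol(B^*)\le11\gamma\Omega kn/\beta^2<\beta kn$.
\end{proof}

\section{Embedding trees}\label{sec:embed}

In this section $\eps\in(0,\frac1{20}]$, $\Omega\ge1$ and $\gamma\in(0,1)$ are fixed, and $(A,B,f,g)$ is a $\gamma$-clean $(\eps,\Omega)$-configuration of type $t$ in $G$.

\subsection{Embedding small trees}

In type~2, a small tree can be attached to any vertex of $A$, whichever $k$ vertices are already in use.

\begin{lemma}\label{lem:small}
Let $t=2$, and let $k$ be large in terms of $\eps,\Omega,\gamma$ and an integer $r$. Let $a\in A$, and let $U\subseteq V$ with $|U|\le k$. Then every rooted tree of order at most $r$ embeds in $G-U$ with its root in $\N(a)$.
\end{lemma}

\begin{proof}
Form a bipartite graph with two copies $x^+,x^-$ of each $x\in V$, and with an edge $x^+y^-$ of weight $f(x,y)$ whenever this weight is positive. Delete all edges at copies of vertices of $U$. As $f^++f^-\le1$, this removes weight at most $k$. Then, while some vertex has positive degree less than $r$, delete its edges.

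Suppose that $q$ vertices are treated in this second phase. It removes weight at most $qr\Omega/k$. Each of the $q$ vertices originally carried weight at least $\gamma$, by (C3), and has lost all of it. So $q\gamma\le2(k+qr\Omega/k)$, which gives $q\le4k/\gamma$ for large $k$. The total weight removed is therefore at most
\[
k+4r\Omega/\gamma<K\le f^+(\N(a)).
\]
Hence some edge $x^+y^-$ with $x\in\N(a)$ survives. Every vertex that is not isolated now has at least $r$ neighbours, and these are copies of distinct vertices of $G-U$. Starting from $x^+$, we embed the tree greedily, never using two copies of the same vertex.
\end{proof}

\subsection{Main embedding lemma}

\begin{lemma}\label{lem:embed}
If $k$ is large in terms of $\eps,\Omega,\gamma$, then $G$ contains every tree $T$ of order $k$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cut} with $r:=\lceil24/(\eps\gamma)\rceil$, so that $|W|\le\eps\gamma k/8$. Root $T$ at a vertex of $W$. Each shrub is then a rooted tree, and the parent of its root, called its \emph{seed}, lies in $W$. If $t=2$, the end $A$-shrubs are \emph{postponed}. All shrubs that are not postponed are \emph{active}.

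Two active shrubs are of the same \emph{kind} if they have the same letter, $A$ or $B$, and are isomorphic as rooted trees. We represent each kind by one of its members $F$, and let $n_F$ be the number of its members. Let $n_B$ be the total number of $B$-shrubs. Put
\[
(h_F,K_F):=\begin{cases}(f,K)&\text{if $F$ is an $A$-shrub,}\\ (g,K/t)&\text{if $F$ is a $B$-shrub.}\end{cases}
\]
Then
\begin{equation}\label{eq:budget}
\sum_F\frac{v(F)\,n_F}{K_F}\le\frac kK=\frac1{1+\eps}.
\end{equation}
This is clear for $t=1$. For $t=2$ the $B$-shrubs are counted twice, but by Lemma~\ref{lem:cut}(c) the postponed shrubs make up for this.

\medskip\noindent\textbf{Step 1: Random splitting.}
The vertices of the representatives are called \emph{roles}. Their number is bounded by some $m$ that depends only on $r$. Let $\delta:=\eps/(4rm)$. For a role $i\in V(F)$ at distance $q$ from the root of $F$, put
\[
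\theta_i:=\frac{n_F}{K_F}+(q+1)\delta,\qquad
p_i:=\begin{cases}h_F^+&\text{if $q$ is even,}\\ h_F^-&\text{if $q$ is odd.}\end{cases}
\]
By~\eqref{eq:budget}, we have $\sum_i\theta_i\le\frac1{1+\eps}+\frac\eps4\le1-\frac\eps2$. Independently for each $v\in V$, place $v$ in the class $V_i$ with probability $\theta_ip_i(v)$, and in a further class $V_0$ with the remaining probability. Since $1-p_i\ge s$ for the roles in $B$-shrubs,
\begin{equation}\label{eq:V0}
\Prob[v\in V_0]\ge\frac\eps2+\sum_i\theta_i\bigl(1-p_i(v)\bigr)\ge\frac\eps2+\frac{n_B}{K/t}\,s(v).
\end{equation}
Vertices of degree more than $\Omega k$ always go to $V_0$.

We use two sorts of tests. First, for $h\in\{f,g\}$ let
\[
\mu_h(x,y):=\frac{k\,h(x,y)}{h^+(x)\,h^-(y)}
\]
on the arcs with $h(x,y)>0$, and let $\mu_h:=0$ on all other pairs. By (C3), $\mu_h\le\Omega/\gamma^2$. The functions $\mu_h(u,\cdot)$ and $\mu_h(\cdot,u)$ are tests at $u$. Their supports have size at most $\Omega k$.

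Second, take a vertex $u$, a set $X\in\{V,A,B\}$ and a class $V_i$, possibly $V_0$. Among the vertices $v\in\N(u)\cap X$ with $\Prob[v\in V_i]>0$, select $\lceil2k/(\delta\gamma)\rceil$, or all of them if there are fewer. The indicator function of the selected set is a test at $u$.

Lemma~\ref{lem:split} applies with some $M=M(\eps,\Omega,\gamma)$. Fix an outcome of positive probability that satisfies its conclusion; in particular $p_i>0$ on $V_i$ for each role $i$. By (C3) and~\eqref{eq:V0}, every non-zero probability $\Prob[v\in V_i]$ is at least $\delta\gamma$. So the tests of the second sort give, for all $u$, $X$ and $V_i$ as above,
\begin{equation}\label{eq:deg}
\deg(u,X\cap V_i)\ge\min\{\Exp\deg(u,X\cap V_i),\,2k\}-k^{2/3}.
\end{equation}

\medskip\noindent\textbf{Step 2: Building the tiles.}
Let $j$ be a child of $i$ in a representative $F$, and let $h:=h_F$. We claim that $G$ has a matching of all of $V_i$ into $V_j$. Suppose that $i$ is at even distance from the root of $F$; in the other case reverse all arcs. For fixed $x$ with $h^+(x)>0$ and fixed $y$ with $h^-(y)>0$, we have
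\[
\Exp\sum_{y'\in V_j}\mu_h(x,y')=\theta_jk=(\theta_i+\delta)k,\qquad
\Exp\sum_{x'\in V_i}\mu_h(x',y)=\theta_ik.
\]
By the tests of the first sort, the matrix $\mu_h$ restricted to $V_i\times V_j$ has all row sums at least $(\theta_i+\delta/2)k$ and all column sums at most $(\theta_i+\delta/2)k$. Adding up the rows indexed by a set $P\subseteq V_i$ shows that $P$ has at least $|P|$ neighbours in $V_j$. The claim follows from Hall's theorem.

Fix such a matching for each edge of each representative. If $\rho$ is the root of $F$, then following the matchings from any $x\in V_\rho$ produces a copy of $F$ with root $x$. We call it an \emph{$F$-tile}. The classes are disjoint and the matchings are injective, so all tiles are pairwise disjoint, and they avoid $V_0$. A vertex \emph{sees} a tile if it is adjacent to its root.

\medskip\noindent\textbf{Step 3: What the vertices of $A$ and $B$ see.}
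For $b\in B$ let $\lambda(b):=\max\{0,\,1-t\,g^+(\N(b))/K\}$. Since $\sigma_B(b)\ge0$, we have $\lambda(b)=0$ if $t=1$, and in both types
\[
g^+(\N(b))\ge(1-\lambda(b))K/t,\qquad s(\N(b)\cap A)\ge\lambda(b)K/t.
\]
If $\rho$ is the root of $F$, then $\Exp\deg(u,V_\rho)=(n_F/K_F+\delta)\,h_F^+(\N(u))$. So~\eqref{eq:deg} yields the following.
\begin{enumerate}[(P1)]
\item If $F$ is an $A$-shrub, then each $a\in A$ sees at least $n_F$ of the $F$-tiles.
\item If $F$ is a $B$-shrub, then each $b\in B$ sees at least $(1-\lambda(b))n_F-k^{2/3}$ of the $F$-tiles, and at least $n_F$ of them if $\lambda(b)=0$.
\end{enumerate}
From~\eqref{eq:V0}, \eqref{eq:deg}, (C1) and (C2) we get two further properties.
\begin{enumerate}[(P1)]
\setcounter{enumi}{2}
\item Each $a\in A$ has at least $\eps\gamma k/4$ neighbours in $B\cap V_0$, and each $x$ with $f^+(x)>0$ has at least $\eps\gamma k/4$ neighbours in $A\cap V_0$.
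\item Each $b\in B$ has at least $\eps\gamma k/4+\lambda(b)n_B$ neighbours in $A\cap V_0$.
\end{enumerate}

\medskip\noindent\textbf{Step 4: Embedding the cut vertices and the active $A$-shrubs.}
These form a subtree of $T$, since all other shrubs are end shrubs. We embed it starting from the root. We map $W\cap T_A$ to $A\cap V_0$, map $W\cap T_B$ to $B\cap V_0$, and map each shrub onto a tile of its kind. The root of $T$ can be placed because both sets are non-empty, by (P3) and (P4).

Suppose that a shrub of kind $F$ is next. Its seed has been mapped to $A$, and fewer than $n_F$ of the $F$-tiles have been used. By (P1), the image of the seed sees an unused one.

Suppose that a vertex $v\in W$ is next. At most $|W|\le\eps\gamma k/8$ vertices of $V_0$ have been used. If the parent of $v$ is in $W$, then it belongs to the other colour class, and (P3) or (P4) provides an image for $v$. Otherwise the parent lies in an $A$-shrub. Both $v$ and the seed of this shrub are in $T_A$, so the parent is at even distance from the root of the shrub. Its image $x$ therefore has $f^+(x)>0$, and (P3) provides an image for $v$.

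\medskip\noindent\textbf{Step 5: Embedding the $B$-shrubs.}
We take these shrubs in non-decreasing order of $\lambda(b)$, where $b\in B$ is the image of the seed. If $b$ sees an unused tile of the right kind, we map the shrub onto it. Otherwise we say that the shrub \emph{fails}. In that case we embed only its root, at an unused neighbour of $b$ in $A\cap V_0$.

We check that such a neighbour exists. Consider a kind $F$ of which some member has failed so far, counting the current shrub. The seed of that member has an image $b'$ with $\lambda(b')\le\lambda(b)$. By (P2) for $b'$, at least $(1-\lambda(b))n_F-k^{2/3}$ shrubs of kind $F$ have received tiles, so at most $\lambda(b)n_F+k^{2/3}$ of them have failed. Summing over the kinds, the number of used vertices of $V_0$ is at most
\[
|W|+\lambda(b)n_B+mk^{2/3}<\eps\gamma k/4+\lambda(b)n_B.
\]
So (P4) provides the required neighbour.

\medskip\noindent\textbf{Step 6: Finishing the embedding.}
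If $t=1$, then no shrub was postponed, and by (P2) none has failed. Thus $T$ is embedded. If $t=2$, it remains to embed the postponed shrubs and the components obtained from the failed shrubs by deleting their roots. Each of these is a tree of order at most $r$, joined to the rest of $T$ by a single edge, whose other end has been mapped to $A$. We add them one at a time by Lemma~\ref{lem:small}, taking for $U$ the current image of the embedding.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Decreasing $\alpha$ weakens the hypothesis, so we may assume that $\alpha\le\frac12$. Put $\eps:=\alpha/10$, take $\Omega$ and $\beta$ from Lemma~\ref{lem:rough}, and put $\gamma:=\beta^3/(12\Omega)$. Choose $k_0$ so that Lemma~\ref{lem:embed} holds for these $\eps,\Omega,\gamma$ and all $k>k_0$. All these constants depend only on $\alpha$.

Let $k>k_0$, let $G$ be as in the theorem, and let $T$ be a tree of order $k$. If $G$ has a subgraph of minimum degree at least $k$, then $T$ embeds in it greedily. Otherwise, by Lemma~\ref{lem:rough}, a subgraph of $G$ has a $\beta$-rough $(\eps,\Omega)$-configuration. By Lemma~\ref{lem:clean} this subgraph has a $\gamma$-clean one, and by Lemma~\ref{lem:embed} it contains $T$. \qed

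\end{document}
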